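\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RCD}{\mathrm{RCD}}

\title{Peak sections and the metric SYZ conjecture\\ for Calabi-Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the metric SYZ conjecture for every polarised maximal degeneration of klt Calabi-Yau pairs, without using a valuative independent basis. For log smooth pairs, the special Lagrangian fibration misses at most a fraction $|\log|t||^{-1+o(1)}$ of the volume, and the exponent $1$ is optimal in every dimension.
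\end{abstract}

\section{Introduction}

Consider a projective family $\pi:(X,B)\to\mathbb D^*$ over the punctured disc with a relatively ample line bundle $L$, all meromorphic at $t=0$. We call it a \emph{polarised degeneration of klt Calabi-Yau (CY) pairs} if $B$ is an effective $\mathbb Q$-divisor, the fibres $(X_t,B_t)$ are connected klt pairs of dimension $n$, and some multiple $m(K_{X/\mathbb D^*}+B)$ has a trivialising section $\Omega^m$ meromorphic at $t=0$. It is \emph{maximal} if its essential skeleton has dimension $n$ (see Section \ref{sec:models}). Throughout we write
\[
\ep=|\log|t||^{-1},\qquad X_t^\circ=X_t^{reg}\setminus \operatorname{Supp}B_t .
\]
The multivalued volume form $\Omega_t$ on $X_t^\circ$ defines a probability measure $\mu_t$ proportional to $|\Omega_t|^2$. By \cite{EGZ}, there is a unique positive current $\omega_t\in c_1(L|_{X_t})$ with bounded potentials such that
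\[
\omega_t^n=(L^n)\mu_t ,
\]
and it is a Ricci-flat K\"ahler metric on $X_t^\circ$. A Lagrangian submanifold of $X_t^\circ$ is \emph{special} if $\Omega_t$ has a single valued branch near it, whose restriction has constant phase. A special Lagrangian $T^n$-fibration is a smooth fibre bundle whose fibres are such tori. The metric form of the Strominger-Yau-Zaslow (SYZ) conjecture then makes sense for pairs.

\begin{conj}\label{conj}
(Metric SYZ conjecture for pairs) For a maximal degeneration and small $t$, there are open sets $U_t\subset X_t^\circ$ carrying special Lagrangian $T^n$-fibrations, with $\mu_t(U_t)\to1$ as $t\to0$.
\end{conj}

Earlier work concerns smooth $X_t$ with trivial canonical bundle and $B=0$.

\begin{enumerate}
\item Particular families were treated first, among them K3 surfaces and hypersurfaces \cite{GW,LiFermat,HJMM}.
\item Y. Li \cite{LiNA} reduced the problem to a comparison property for the non-archimedean CY potential. In \cite{Li26} he deduced a weak version of this property, and hence the conjecture, from the existence of valuative independent bases of the section ring.
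\item Blum and Liu \cite{BL} constructed such bases, completing the proof in the smooth case. Their bases also exist for pairs, but the metric results of \cite{Li26} are for manifolds, and give no rate for $\mu_t(U_t)\to1$.
\end{enumerate}

Our first result allows arbitrary klt singularities and a boundary divisor.

\begin{thm}\label{thm:klt}
Conjecture \ref{conj} holds for every polarised maximal degeneration of klt CY pairs.
\end{thm}

The proof uses neither valuative independence nor non-archimedean geometry. We average the CY potential over the tori in a logarithmic chart. Where the limit of these convex averages is twice differentiable, H\"ormander's theorem extends suitable monomials to global sections, and these bound the potential from below.

Our second result gives a rate when $\omega_t$ has cone singularities.

\begin{thm}\label{thm:rate}
Assume in addition that $X_t$ is smooth and $B_t$ has simple normal crossing support. For every $\eta>0$ and all sufficiently small $t$, one can choose $U_t$ with
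\[
\mu_t(X_t\setminus U_t)\le |\log|t||^{-1+\eta},
\]
and with all fibres isotopic in $X_t^\circ$ to one vanishing torus.
\end{thm}

\begin{prop}\label{prop:sharp}
In every dimension $n\geq1$ there is a degeneration as in Theorem \ref{thm:rate}, and $c>0$, such that $\mu_t(X_t\setminus U_t)\ge c|\log|t||^{-1}$ for every open set $U_t$ fibred by special Lagrangian tori homotopic to a vanishing torus.
\end{prop}

\begin{rmk}
The loss $\eta$ is not removed here. We also obtain no rate for general singular $X_t$; the missing input is the synthetic Ricci bound and density gap of Lemma \ref{lem:cone}. The examples in Proposition \ref{prop:sharp} have $B\ne0$, and no optimality is claimed for $B=0$.
\end{rmk}

\begin{rmk}
Torus averaging and the use of Savin's theorem come from Li \cite{LiFermat,LiNA}, and the perturbation of flat tori from Y. Zhang \cite{Zhang}. Lemma \ref{lem:poly}(1) is a crude version of Li's uniform Skoda inequality \cite{LiSkoda}. The reference weight in Section \ref{sec:average} and the diameter bound follow Li-Tosatti \cite{LT}. Peak sections are used as by Tian and Donaldson-Sun \cite{DS}. Lemma \ref{lem:var} is an infinitesimal form of the flow arguments of Colding-Naber \cite{CN} and Kapovitch-Wilking \cite{KW}. The covering argument is in the style of Cheeger-Naber \cite{ChN}, and Section \ref{sec:entropy} uses Ni's entropy \cite{Ni} in half the dimension.
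\end{rmk}

\textbf{Organisation}. Section \ref{sec:background} collects background on models, almost flat tori and Ricci lower bounds. Theorem \ref{thm:klt} is proved in Section \ref{sec:peak}. In Section \ref{sec:rate} we continue the fibration from one ball to the rest of the manifold by an induction on scales. This gives Theorem \ref{thm:rate}, after which we prove Proposition \ref{prop:sharp}.

\section{Degenerations, tori and Ricci curvature}\label{sec:background}

\subsection{Models and volume forms}\label{sec:models}

We may make a finite base change, shrink the disc, and replace $L$ by a multiple. Semistable reduction then gives a manifold $\mathcal X$, projective over $\mathbb D$, with reduced central fibre $\mathcal X_0$ and a modification $\mathcal X|_{\mathbb D^*}\to X$. There is a horizontal divisor $\mathcal H$ such that $\mathcal X_0+\mathcal H$ has simple normal crossings, and for the fibre $Y_t$ of $\mathcal X$, the complement $Y_t\setminus\mathcal H$ is a Zariski open subset of $X_t^\circ$. We arrange that $L$ extends to $\mathcal X$ with a smooth metric of curvature $\theta\ge0$.

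Near a point of $\mathcal X_0$ there are coordinates with $t=z_0\cdots z_p$ and
\begin{equation}\label{eq:volume}
|\Omega_t|^2=|f|^2\prod_{i\le p}|z_i|^{2a_i}\prod_{j>p}|z_j|^{-2b_j}\,\lambda .
\end{equation}
Here $f$ is a holomorphic unit, $b_j<1$, and $\lambda$ is Lebesgue measure in $\log z_1,\dots,\log z_p$, $z_{p+1},\dots,z_n$. Multiplying $\Omega^m$ by a power of $t$, we assume that the smallest exponent $a_i$ on $\mathcal X_0$ is zero. A \emph{deep point} is a point with $p=n$ and all $a_i=0$. Maximality means that deep points exist.

At a deep point put $w_j=\log z_j=x_j+\sqrt{-1}y_j$ for $1\le j\le n$. Let $\omega_0$ be the flat K\"ahler form in $w$, and
\[
\Delta^0=\{\xi\in\R^n:\xi_j<0,\ \textstyle\sum\xi_j>-1\},\qquad Y_t(E)=\{\ep x\in E\}\quad(E\Subset\Delta^0).
\]
The tori $x=\text{const}$ are the \emph{vanishing tori}. Integrating (\ref{eq:volume}) in polar coordinates, as in \cite{BJ}, gives
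\begin{equation}\label{eq:density}
\mu_t=\ep^n|f_t|^2\lambda\quad\text{on }Y_t(E),
\end{equation}
where $f_t$ is holomorphic and tends uniformly to a nonzero constant. It also shows that the limiting mass of the union of the $Y_t(E)$, over all deep points, tends to $1$ as $E$ exhausts $\Delta^0$.

\subsection{Flat charts and special Lagrangian tori}

Let $(M,g,\omega)$ be a Ricci-flat K\"ahler $n$-fold, and fix an embedded $n$-torus $T_0\subset M$. Let $\Lambda$ be large and put $r=\Lambda^2$. On $\R^n_y/\Gamma\times\R^n_x$ take the standard flat CY structure whose holomorphic volume form restricts to $dy_1\wedge\dots\wedge dy_n$ on the tori.

\begin{Def}
A \emph{$\Lambda$-chart} with centre $p$ is an embedding $\Phi:\R^n/\Gamma\times\{|x|\le r\}\to M$ with $\Phi(0,0)=p$, together with a parallel $(n,0)$-form $\Omega$ of standard norm on its image, such that:
\begin{enumerate}
\item[(C1)] $\R^n/\Gamma$ has diameter at most $\Lambda$, and nonzero vectors of $\Gamma$ have length at least $\Lambda^{-1}$.
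\item[(C2)] The difference $\mathcal E$ between $\Phi^*(g,\omega,\Omega)$ and the flat structure satisfies $r^k|\partial^k\mathcal E|<\Lambda^{-1}$ for $0\le k\le5$.
\item[(C3)] $\Phi^*\omega$ is exact, and the central torus is isotopic to $T_0$ and has $\int\Omega=1$.
\end{enumerate}
We denote by $W$ the open set of centres of $\Lambda$-charts.
\end{Def}

\begin{lem}\label{lem:fibration}
For $\Lambda\ge\Lambda(n)$, there is an open set $U$ containing the $r/4$-neighbourhood of $W$, fibred by special Lagrangian tori $T$ of volume $1$ and diameter at most $2\Lambda$, all isotopic to $T_0$. The conditional measure of $\vol$ on $T$ is $(1+O(\Lambda^{-1}))\vol_T$. On the part $|x|\le r/3$ of any chart, the orthogonal projection $P$ onto the normal space of the fibres is within $C\Lambda^{-1}$ of the projection onto the $x$-directions.
\end{lem}

\begin{proof}
Rescale lengths by $\Lambda^{-1}$. For $|x_0|<3\Lambda/4$, we seek a graph $x=x_0+\zeta(y)$, with $\zeta$ of mean zero, on which $\omega$ and $\operatorname{Im}\Omega$ vanish. By (C3) both forms restrict to exact forms. In the flat model the linearisation is $\zeta\mapsto(d\zeta,d^*\zeta)$, an isomorphism from mean zero $1$-forms onto exact $2$-forms and mean zero functions. Its inverse is bounded from $C^{k,\alpha}$ to $C^{k+1,\alpha}$ independently of $\Gamma$, by the Poincar\'e inequality and Schauder estimates on the universal cover. The implicit function theorem gives a solution, unique in a $C^{1,\alpha}$-ball of fixed size, with
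\[
\|\zeta\|_{C^{2,\alpha}}+\|\partial_{x_0}\zeta\|_{C^{2,\alpha}}\le C\Lambda^{-1}.
\]
These graphs form a local fibration with the stated properties. Let $U$ be the union of those with $|x_0|<\Lambda/2$, over all charts.

Suppose a graph $T'$ from a second chart meets one of them. It has diameter at most $2$ and second fundamental form $O(\Lambda^{-1})$. Thus the functions $x_j|_{T'}$ have Hessian, and hence gradient, $O(\Lambda^{-1})$. So $T'$ covers $\R^n/\Gamma$, with degree one by comparison of volumes. It is therefore a $C^2$-small graph, and (C3) determines its phase. By uniqueness it belongs to the first family.
\end{proof}

We set $P=0$ outside $U$. Since a fibre $T$ is minimal and has $\lambda_1(T)\ge c\Lambda^{-2}$, any smooth function $f$ satisfies
\begin{equation}\label{eq:minimal}
\int_T\langle g-P,\Hess f\rangle=0,\qquad \int_T|(1-P)\nabla f|^2\le C\Lambda^2\int_T|\Hess f|^2 .
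\end{equation}

\subsection{Spaces of nonnegative Ricci curvature}

Section \ref{sec:rate} needs the following facts about $\RCD(0,2n)$ spaces. Convergence means pointed measured Gromov-Hausdorff convergence.

\begin{enumerate}
\item[(R1)] The Bishop-Gromov and Poincar\'e inequalities hold. So does the segment inequality \cite{CC,Deng}: for $h\ge0$ and minimising geodesics $\gamma_{yz}$,
\[
\fint_{B(x,\rho)}\fint_{B(x,\rho)}\int_{\gamma_{yz}}h\ \le\ C\rho\fint_{B(x,2\rho)}h .
\]
\item[(R2)] For test functions $f$ and $\phi\ge0$, we have \cite{Gigli}
\[
\tfrac12\int|\nabla f|^2\Delta\phi-\int\phi\langle\nabla f,\nabla\Delta f\rangle\ge\int\phi|\Hess f|^2 .
\]
If the left side is always at least $\frac1n\int\phi(\Delta f)^2$, the space is $\RCD(0,n)$ \cite{EKS}. At positive times, heat flows of convergent data converge strongly, with their gradients and Laplacians \cite{AH}.
\item[(R3)] There is an integer $k$, the \emph{essential dimension}, such that almost every point is \emph{regular}, meaning that all its tangent cones are $\R^k$ \cite{BS}. It is lower semicontinuous under convergence \cite{Kit}. Almost every pair of points is joined by a geodesic along which the blow ups converge to $\R^k$ uniformly \cite{CN,Deng}.
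\item[(R4)] Given $\delta>0$, if $(X,d/\rho,x)$ is close enough to $\R^k$, then $B(x,\rho)$ has a \emph{$\delta$-splitting map} \cite{BPS}. This is a harmonic $u:B(x,20\rho)\to\R^k$ with
\[
|\nabla u|\le C_0(n),\qquad\fint|G-I|\le\delta,\qquad\rho^2\fint|\Hess u|^2\le\delta^2,
\]
where $G=(\langle\nabla u_i,\nabla u_j\rangle)$.
\item[(R5)] On an $\RCD(0,n)$ space of essential dimension $n$, the measure is a multiple of Hausdorff measure \cite{BGHZ}. Hence the non-regular points have Hausdorff dimension at most $n-1$, and $(X,d/s,y')\to\R^n$ as $s\to0$ and $y'$ tends to a regular point \cite{DPG}.
\item[(R6)] The heat kernel $H=H(x,\cdot,\tau)$ satisfies, with $d=d(x,\cdot)$ \cite{JLZ,JZ},
\[
ce^{-Cd^2/\tau}\le H\vol B(x,\sqrt\tau)\le Ce^{-cd^2/\tau},\qquad|\nabla\log H|\le C(\tau^{-1/2}+d/\tau).
\]
\end{enumerate}

\begin{lem}\label{lem:cone}
In the setting of Theorem \ref{thm:rate}, the metric completion of $(X_t^\circ,\omega_t)$ is a compact $\RCD(0,2n)$ space. The $\sigma$-neighbourhood of $\operatorname{Supp}B_t$ has volume $O_t(\sigma^2)$. The volume density at its points is at most $1-b$, where $b$ is the smallest coefficient of $B$.
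\end{lem}

\begin{proof}
Fix $t$, and replace the factors $|s_j|^{-2b_j}$ of $\mu_t$ along $B_t$ by $(|s_j|^2+\sigma)^{-b_j}$. By Guenancia-P\u aun \cite{GP}, the K\"ahler metrics with these normalised volume forms lie between a fixed K\"ahler form and a fixed cone metric, and converge smoothly to $\omega_t$ on $X_t^\circ$. Their Ricci forms are bounded below by a fixed smooth form. So the completion is a noncollapsed Ricci limit, and is $\RCD(-K,2n)$ for some $K$. The divisor has zero capacity and $\omega_t$ is Ricci-flat outside it, so we may take $K=0$ by Honda's criterion \cite{Honda}. By the H\"older estimate of \cite{GP}, the tangent cones along the divisor are products of Euclidean space with flat cones of angles $2\pi(1-b_j)$. This gives the density bound, and comparison with the cone metric gives the volume bound.
\end{proof}

\section{Peak sections and the generic region}\label{sec:peak}

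In this section $(X,B)$ is any maximal degeneration of klt CY pairs. Constants are independent of small $t$, and the exponent $N$ may increase from line to line. Write $\omega_t=\theta+dd^c\varphi$ on $Y_t$, with $\sup\varphi=0$. Let $h=e^{-2v}$ be the corresponding metric on $L$, so that locally $\omega_t=dd^cv$. For sections of $L^k$ put $\|s\|^2=\int|s|_h^2\,d\mu_t$.

\subsection{Estimates with polynomial loss}

\begin{lem}\label{lem:poly}
There is $N$ such that:
\begin{enumerate}
\item $\int e^{-\ep^N\psi}d\mu_t\le C$ for every $\theta$-psh $\psi$ on $Y_t$ with $\sup\psi=0$;
\item $|\varphi|\le\ep^{-N}$;
\item $\sup|s|_h\le C_k\ep^{-N}\|s\|$ for $s\in H^0(X_t,L^k)$.
\end{enumerate}
\end{lem}

\begin{proof}
\begin{enumerate}
\item Cover $\mathcal X_0$ by finitely many polydiscs as in (\ref{eq:volume}), each inside a much larger one on which $\theta$ has a bounded negative potential. Suppose $\sup\psi\ge-A$ on a small polydisc, with $A\ge1$. Adding the potential gives a psh function $\psi'\le0$. Let $M(x)$ be its maximum over the points with $\log|z_i|=x_i$ for $1\le i\le p$, the coordinates $z_j$ for $j>p$ staying in the small polydisc. Then $M$ is convex and nonpositive on a simplex of diameter $O(\ep^{-1})$. The small polydisc lies over points at definite distance from the boundary of this simplex, so $M\ge-CA/\ep$ there.

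Cover the part of $Y_t$ in the small polydisc by $O(\ep^{-p})$ boxes, in each of which $x$ ranges over a unit cube. The local exponential integrability of psh functions \cite[Thm. 4.4.5]{Hor} gives $\int e^{-c\ep\psi/A}d\lambda\le C$ on each box.

If a second small polydisc overlaps the first on $\mathcal X_0$, the overlap contains a smooth point of $\mathcal X_0$, and so has $\lambda$-measure at least $c$ in some box. Hence $\sup\psi\ge-CA/\ep$ on the second polydisc. As $\mathcal X_0$ is connected, we may take $A=\ep^{-N}$ for all of them. Finally $\mu_t\le C\ep^n\prod|z_j|^{-2b_j}\lambda$ with $b_j<1$, so we apply H\"older's inequality and sum over the boxes.

\item We follow Ko\l odziej's method \cite{Kol,EGZ}. Put $\alpha=\ep^N$, and let $\operatorname{Cap}$ be the normalised Monge-Amp\`ere capacity of $\theta$. Item 1 and the Alexander-Taylor inequality give
\[
\mu_t(E)\le Ce^{-\alpha\operatorname{Cap}(E)^{-1/n}}\le C\alpha^{-2n}\operatorname{Cap}(E)^2 .
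\]
Let $\psi$ be $\theta$-psh with oscillation at most $K-1$, and put $g(A)=\mu_t\{\psi-\varphi>A\}$. For $0<\delta\le1$, the comparison principle gives $\delta^n\operatorname{Cap}\{\psi-\varphi>A+\delta K\}\le g(A)$. Thus $g(A+\delta K)\le C(\alpha\delta)^{-2n}g(A)^2$. Iterating with $\delta=2^{-j}/K$, we get
\begin{equation}\label{eq:DG}
g(A)\le c(\alpha/K)^{2n}\quad\Longrightarrow\quad\psi-\varphi\le A+1 .
\end{equation}
For $\psi=0$ we have $g(A)\le Ce^{-\alpha A}$, which proves item 2.

\item Normalise $\|s\|=1$, and put $\psi=\max(\varphi+k^{-1}\log|s|_h,\inf\varphi)$. Then $g(A)\le e^{-2kA}$ for $A>0$. With item 1, this gives $\sup\psi\le C/\alpha$, so the oscillation of $\psi$ is polynomial in $\ep^{-1}$. Apply (\ref{eq:DG}) with $A=N'k^{-1}\log\ep^{-1}$ and $N'$ large.\qedhere
\end{enumerate}
\end{proof}

\subsection{Torus averages}\label{sec:average}

Fix a deep point, and a frame of $L$ on $\mathcal X$ near it. Then $v$ is a smooth psh function on $Y_t(E)$ with $|v|\le\ep^{-N}$. Its torus average $\bar v(x)$ is convex. Put $u_t(\xi)=\ep\bar v(\xi/\ep)$.

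By projectivity we may choose $z_j=\sigma_j/\sigma_0$ for $1\le j\le n$, where the $\sigma_j$ are sections of some $L^{k_0}$, meromorphic at $t=0$. The \emph{reference weight}
\[
v_1=\frac1{k_0\ep}\log\sum_{j=0}^n|\sigma_j|^{\ep}
\]
is a psh weight on $L|_{X_t}$. In the chart it equals $k_0^{-1}\log|\sigma_0|+(k_0\ep)^{-1}\log(1+\sum e^{\ep x_j})$, so
\begin{equation}\label{eq:ref}
dd^cv_1\ge c\,\ep\,\omega_0\quad\text{on }Y_t(E).
\end{equation}
Its potential relative to $\theta$ has supremum $O(\ep^{-1})$ in absolute value. By Lemma \ref{lem:poly}, if $\tau$ is a large enough power of $\ep$, then
\begin{equation}\label{eq:tau}
\tau(v_1-v)\le1,\qquad\int e^{4\tau(v-v_1)}d\mu_t\le C .
\end{equation}

\begin{lem}\label{lem:convex}
After subtracting affine functions, every sequence $u_{t_i}$ with $t_i\to0$ has a subsequence converging locally uniformly on $\Delta^0$ to a convex function $u$. At almost every point, $u$ is twice differentiable with positive definite Hessian.
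\end{lem}

\begin{proof}
The non-pluripolar product $\omega_t\wedge(dd^cv_1)^{n-1}$ has mass at most $(L^n)$ \cite{BEGZ}. By (\ref{eq:ref}), $\int_{Y_t(E)}\omega_t\wedge\omega_0^{n-1}\le C\ep^{1-n}$. This says $\int_E\Delta u_t\le C$, which gives compactness modulo affine functions.

For a real symmetric $A>0$ with $\det A=1$, (\ref{eq:density}) and the arithmetic-geometric mean inequality give $\sum A_{jk}v_{j\bar k}\ge c\ep$. Averaging and passing to the limit, $\tr(AD^2u)\ge c$ as measures. The absolutely continuous part obeys the same inequality, and Alexandrov's theorem finishes the proof.
\end{proof}

\begin{lem}\label{lem:dips}
Fix $a>0$ and $E\Subset\Delta^0$. Suppose $\ep x_0\in E$, and $\nabla\bar v$ has oscillation at most $a$ on $\{|x-x_0|\le\ep^{-1/2}\}$. Then for small $t$, on $\{|x-x_0|\le1\}$ we have
\[
v\le\bar v+Ca,\qquad\int e^{c(\bar v-v)/a}d\lambda\le C,
\]
where $c,C$ depend only on $n$.
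\end{lem}

\begin{proof}
The positive measures $\Delta v$ and $\Delta\bar v$ have equal mass, at most $Ca$, over any unit ball in the given region. On $T^n\times\R^n$, the Green kernel for functions of zero torus average is integrable and decays exponentially. Apply it to $v-\bar v$, cut off at distance $\ep^{-1/2}/2$ from $x_0$. The cutoff error is $O(\ep^{-N}e^{-c/\sqrt\ep})$, so $v-\bar v$ has $L^1$-norm at most $Ca$ on $\{|x-x_0|\le3\}$. If $\ell$ is the tangent plane of $\bar v$ at $x_0$, then $(v-\ell)/a$ is therefore psh with bounded $L^1$-norm. Both claims follow from the mean value inequality and \cite[Thm. 4.4.5]{Hor}.
\end{proof}

\subsection{Smooth convergence}

\begin{prop}\label{prop:smooth}
Along the subsequence of Lemma \ref{lem:convex}, there is an open set $O\subset\Delta^0$ of full measure on which $u$ is smooth with $D^2u>0$. Moreover the functions $V_t(\zeta)=\ep v(\zeta/\ep)$, minus affine functions of $\operatorname{Re}\zeta$, converge to $u(\operatorname{Re}\zeta)$ in $C^\infty_{loc}(O+\sqrt{-1}\R^n)$.
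\end{prop}

\begin{proof}
Take a point where $u$ has positive definite Hessian $Q$. Use it as the origin for $\xi$, and put $q(\xi)=\frac12\langle Q\xi,\xi\rangle$. Fix a small $\delta>0$. The constants $c,C$ below may depend on $Q$, but not on $\delta$ or on the radius $\rho$.

\begin{enumerate}
\item Choose $\rho>0$ so small that for small $t$, after subtracting an affine function,
\[
|u_t-q|\le\delta^2\rho^2,\qquad|\nabla u_t-\nabla q|\le\delta^2\rho\qquad\text{on }|\xi|\le4\rho .
\]
This is possible by twice differentiability and convexity. Put $k=\lceil1/(\delta\rho)\rceil$. Lemma \ref{lem:dips} applies with $a=3\delta^2\rho$, and $ka=O(\delta)$. Hence
\begin{equation}\label{eq:integrable}
\int_{|\xi|\le3\rho}e^{4k(\bar v-v)}d\mu_t\le C .
\end{equation}

\item Let $|\xi_0|\le\rho$. Since $1/k\le\delta\rho$, there is an affine function $\ell(x)$ with slope in $k^{-1}\Z^n$, such that
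\begin{equation}\label{eq:ell}
\ep(\bar v-\ell)=q(\xi-\xi_0)+O(\delta\rho^2)\qquad\text{on }|\xi|\le4\rho .
\end{equation}
Then $e^{k\ell(w)}$ is a monomial, which we view as a local section of $L^k$. Let $\chi(\xi)$ be a cutoff function, equal to $1$ for $|\xi|\le2\rho$ and supported in $|\xi|\le3\rho$. Put $s_0=\chi e^{k\ell(w)}$ and $R=k\rho^2/\ep$. By (\ref{eq:integrable}) and (\ref{eq:ell}), $\|s_0\|\le e^{C\delta R}$.

\item The manifold $Y_t\setminus\mathcal H$ has a complete K\"ahler metric, and $|\Omega_t|$ defines a flat metric on its canonical bundle. So we can solve $\bar\partial s'=\bar\partial s_0$ by the H\"ormander-Demailly theorem \cite{Dem}, with the weight $(k-\tau)v+\tau v_1$. Its curvature is nonnegative, and at least $c\tau\ep\omega_0$ on the support of $\chi$. By (\ref{eq:tau}),
\[
\|s'\|^2\le\ep^{-N}\int_{2\rho\le|\xi|\le3\rho}e^{2k(\ell-v)}e^{2\tau(v-v_1)}d\mu_t .
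\]
On this annulus $k(\bar v-\ell)\ge cR$. Now (\ref{eq:tau}), (\ref{eq:integrable}) and Cauchy-Schwarz give $\|s'\|\le e^{-cR}$ for small $t$.

The holomorphic section $s=s_0-s'$ is square integrable. As $B$ is effective, $s$ extends across the divisors of $X_t$, and then to all of $X_t$ by normality. Lemma \ref{lem:poly}(3) yields $\sup|s|_h\le e^{C\delta R}$.

\item Within unit $x$-distance of the torus over $\xi_0$, the section $s'$ is holomorphic, and $k(v-\ell)\le C\delta R$ by Lemma \ref{lem:dips}. The mean value inequality gives $|s'|e^{-k\ell}\le\ep^{-N}e^{(C\delta-c)R}\le\frac12$ on this torus. So at each of its points,
\[
\tfrac12e^{k(\ell-v)}\le|s|_h\le e^{C\delta R}.
\]
Together with the upper bound, this says $\ep|v-\bar v|\le C\delta\rho^2$ there. As $\xi_0$ was arbitrary, we have, up to an affine function,
\begin{equation}\label{eq:C0}
|V_t-q|\le C\delta\rho^2\qquad\text{on }|\operatorname{Re}\zeta|\le\rho .
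\end{equation}

\item By (\ref{eq:density}) and the Cauchy estimates, $\det(\partial_j\bar\partial_kV_t)$ converges smoothly to a constant $c_0>0$. Touching $V_t$ from above and below by translates of $q\pm C\delta|\zeta|^2$, and letting $\delta\to0$, we get $\det(\partial_j\bar\partial_kq)=c_0$. Savin's small perturbation theorem \cite{Savin} says that a solution which is sufficiently $C^0$-close to such a quadratic, with right hand side sufficiently close to $c_0$, is $C^{2,\alpha}$-close to it on a smaller ball. By (\ref{eq:C0}) this applies for small $\delta$. Schauder estimates give smooth convergence near our point. Let $O$ be the union of these neighbourhoods.\qedhere
\end{enumerate}
\end{proof}

\begin{lem}\label{lem:seed}
Along this subsequence, let $T_0$ be a vanishing torus, and scale $\omega_t$ so that a parallel $(n,0)$-form of standard norm has period $1$ on $T_0$. If $\Lambda\to\infty$ with $\Lambda\le\ep^{-1/4}$, and $E\Subset O$, then eventually $Y_t(E)\subset W$. The lattices $\Gamma$ of these charts lie in a compact family.
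\end{lem}

\begin{proof}
The scaled form is comparable to $\ep^{-1}\omega_t$. In the coordinates $w$, it is uniformly equivalent to $\omega_0$, and the $k$-th derivatives of $g,\omega,\Omega$ are $O(\ep^k)$. Freeze the coefficients at a point. As $\omega$ is exact and the period is $1$, the frozen structure becomes standard up to $O(\ep)$ after a bounded real linear change of $w$. The error in (C2) is $O(\ep\Lambda^2)=o(\Lambda^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:klt}]
Take any sequence $t_i\to0$, and pass to a subsequence for which Proposition \ref{prop:smooth} holds at every deep point. For suitable compact sets $E\subset O$, the sets $Y_t(E)$ have total mass as close to $1$ as we wish. By Lemmas \ref{lem:seed} and \ref{lem:fibration}, they have disjoint neighbourhoods carrying special Lagrangian fibrations. Since the sequence was arbitrary, the theorem follows.
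\end{proof}

\section{The size of the fibred region}\label{sec:rate}

We now assume the hypotheses of Theorem \ref{thm:rate}. In this section $X$ is the completion of $X^\circ=X_t^\circ$, scaled as in Lemma \ref{lem:seed}, and $W,U,P$ refer to $M=X^\circ$. Constants depend only on $n$ unless indicated, and $\Lambda$ is large depending also on $B$. We say that a set \emph{fills} $\kappa$ of a ball if it contains at least that fraction of its volume.

The volume bound in Lemma \ref{lem:cone} has two consequences. By the segment inequality, almost every geodesic avoids the divisor. Also, the divergence theorem holds for bounded vector fields with $\nabla V\in L^1$.

\subsection{Volumes of small balls}

Fix a smooth nonincreasing $\psi\ge0$ on $[0,\infty)$, constant on $[0,\frac12]$ and zero on $[1,\infty)$, with $\int_{\R^{2n}}\psi(|z|)=1$. Put
\[
F_s(y)=\log\Big(s^{-2n}\int\psi\big(d(y,z)/s\big)\,dz\Big),\qquad F=F_1 .
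\]
Then $F_s\le0$ and $|\nabla F_s|\le C/s$. The volume ratio of $B(y,s/2)$ is at least $e^{F_s(y)}$.

\begin{lem}\label{lem:var}
There is a linear operator $\mathcal L_s$ from $2$-tensors to functions, with
\[
|\mathcal L_sS(y)|\le C\sup_{B(y,s)}|S|,\qquad\int_E|\mathcal L_sS|\le C\int_{B(E,2s)}|S|,
\]
such that $\langle V,\nabla F_s\rangle=\mathcal L_s(\nabla V)$ for bounded vector fields $V$ that are smooth on $X^\circ$ and have $\nabla V\in L^1$. The identity is local. It holds for almost every $y$, and for every $y$ with $B(y,2s)\subset X^\circ$.
\end{lem}

\begin{proof}
The first variation of length gives
\[
\langle V(y),\nabla_yd\rangle+\langle V(z),\nabla_zd\rangle=\int_{\gamma_{yz}}\nabla V(\dot\gamma,\dot\gamma).
\]
Differentiating $F_s$ and integrating by parts in $z$, we obtain the identity with
\[
\mathcal L_sS(y)=\frac{\int\big(s^{-1}\psi'(d/s)\int_{\gamma_{yz}}S(\dot\gamma,\dot\gamma)+\psi(d/s)\tr S(z)\big)dz}{\int\psi(d/s)\,dz}.
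\]
The bounds follow from volume doubling and the segment inequality.
\end{proof}

The function $F$ controls the lattice of a chart. Suppose $\Phi$ satisfies (C2) and (C3), and let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $\Gamma$. By Minkowski's theorem $\prod\lambda_j\asymp1$, while $e^{F(p)}\asymp\prod\min(1,\lambda_j)$. Therefore
\begin{equation}\label{eq:lattice}
ce^{F(p)}\le\lambda_1\le\lambda_n\le Ce^{-F(p)} .
\end{equation}

\begin{Notation}
We write $W(\ell)=W\cap\{F\ge-\ell\}$ and $\ell_0=\frac18\log\Lambda$. For a map $u$ to $\R^n$, we denote by $e_1,\dots,e_{2n}$ the vector fields $\nabla u_j,J\nabla u_j$.
\end{Notation}

\subsection{Continuation of charts}

\begin{lem}\label{lem:step}
There is $a=a(n)>2$ with the following property. Let $p\in W$, and let $u:B(p,100r)\to\R^n$ be harmonic, with
\[
|\nabla u|\le C_0,\qquad\|G(p)-I\|\le\tfrac1{10},\qquad\fint_{B(p,100r)}|\Hess u|^2\le\Lambda^{-a}.
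\]
Then the Gram matrix of the $e_j$ is within $\frac15$ of $I$ on $B(p,2)$, and every $q\in B(p,1)$ with $F(q)\ge-\frac12\log\Lambda$ lies in $W$.
\end{lem}

\begin{proof}
Call a quantity \emph{negligible} if it is $O(\Lambda^{-a'})$, where $a'\to\infty$ as $a\to\infty$. Wherever the geometry is bounded at scale $\Lambda^{-3}$, the derivatives of $u$ are bounded by powers of $\Lambda$. By doubling and interpolation, $\Hess u$ is negligible there, with any fixed number of derivatives.

\begin{enumerate}
\item This applies on the inner half of the chart at $p$, where the Christoffel symbols are $O(\Lambda^{-3})$. So $\partial^2u=O(\Lambda^{-3})$. Each $u_j$ has a critical point on each torus, hence $\partial_yu=O(\Lambda^{-2})$, and $\partial_xu$ is constant up to $O(\Lambda^{-1})$. This proves the claim on the Gram matrix. It also shows that the level set of $u$ through $q$ has a component $T\ni q$ which is a graph of slope $O(\Lambda^{-2})$ over $\R^n/\Gamma$.

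\item Next we show that the geometry is bounded on $B(p,30r)$. Put $s=\Lambda^{-2}$. Let $0\le\chi\le1$ be a Lipschitz function of the Gram matrix of the $e_j$, equal to $1$ within $\frac13$ of $I$ and to $0$ beyond $\frac12$. By Lemma \ref{lem:var}, the function $f=\chi\cdot(1+F_s)_+$ satisfies
\[
|\nabla f|\le C\sum_j\big(|\nabla e_j|+|\mathcal L_s\nabla e_j|\big),
\]
so $\fint_{B(p,50r)}|\nabla f|$ is negligible. By the Poincar\'e inequality and doubling, the averages of $f$ over all balls of radius $\Lambda^{-3}$ centred in $B(p,40r)$ agree up to a negligible error. In the chart $f\ge1-C/\Lambda$ near $p$. Since $|\nabla F_s|\le C\Lambda^2$, we get $F_s\ge-C/\Lambda$ throughout $B(p,40r)$.

By Lemma \ref{lem:cone} this ball lies in $X^\circ$. By Anderson's volume gap theorem \cite{And}, the geometry of $B(p,30r)$ is bounded at scale $c\Lambda^{-2}$. Hence the $e_j$ are parallel up to negligible error on $B(p,20r)$. They form a frame, so the curvature is negligible too.

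\item Change $u$ affinely so that $u(q)=0$ and $G(q)=I$. The torus $T$ has negligible second fundamental form and curvature. By Bochner's formula and elliptic estimates, an orthonormal basis of its $n$ harmonic $1$-forms is parallel up to negligible error. So the Albanese map $T\to\R^n/\Gamma'$ is a local diffeomorphism, isometric up to negligible error. It is a diffeomorphism because it is an isomorphism on $\pi_1$.

Let $\Phi'(y,x)$ be the time one flow of $\sum x_jG^{jk}\nabla u_k$ from $y\in T$, for $|x|\le r$. Since $u\circ\Phi'=x$, this is an embedding. Its coordinate vector fields are parallel up to negligible error, so $g,\omega,\Omega$ have constant coefficients up to a negligible error in $C^5$. Condition (C3) is inherited from the old chart.

Exactness forces $\omega|_T$ to be negligible. So after an orthogonal change of $x$, the structure $(g,\omega)$ is standard up to negligible error, and the period condition then does the same for $\Omega$. This gives (C2) when $a$ is large. Finally (C1) follows from (\ref{eq:lattice}).\qedhere
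\end{enumerate}
\end{proof}

\begin{lem}\label{lem:spread}
For $0<\kappa<\frac12$ there are $\delta_\kappa,C_\kappa>0$ such that the following holds for $\Lambda$ large depending on $\kappa$. Let $\rho\ge\frac12$, $\delta\le\delta_\kappa$ and $\ell\le\frac13\log\Lambda$. Let $u$ be a harmonic map from $B'=B(x,10\rho+200r)$ to $\R^n$, with $|\nabla u|\le C_0$ and
\[
\fint_{B(x,\rho)}|G-I|\le\delta_\kappa,\quad\rho^2\fint_{B(x,10\rho)}|\Hess u|^2\le\delta^2,\quad\rho\fint_{B'}|\Hess u|^2\le\Lambda^{-a-1}.
\]
If $W(\ell)$ fills $\kappa$ of $B(x,\rho)$, then $W(\ell+C_\kappa\delta)$ fills $1-\kappa$ of it.
\end{lem}

\begin{proof}
Put $h_1=|\Hess u|+\sum|\mathcal L_1\nabla e_j|$ and $h_2(y)=\fint_{B(y,101r)}|\Hess u|^2$. Their averages over $B(x,2\rho)$ are at most $C\delta/\rho$ and $C\Lambda^{-a-1}/\rho$. By the segment and Chebyshev inequalities, there is $p\in W(\ell)\cap B(x,\rho)$ with $\|G(p)-I\|\le\frac1{20}$ and $h_2(p)\le C_\kappa\Lambda^{-a-1}$, such that
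\[
\int_{\gamma_{pz}}h_1\le C_\kappa\delta,\qquad\int_{\gamma_{pz}}h_2\le C_\kappa\Lambda^{-a-1}
\]
for a set of $z$ filling $1-\kappa$ of the ball. Along such a geodesic $\gamma$ we have $\|G-I\|\le\frac1{10}$. Every point of $\gamma$ is within distance $1$ of a point where $h_2\le C_\kappa\Lambda^{-a-1}$. So the Hessian hypothesis of Lemma \ref{lem:step} holds all along $\gamma$.

Suppose $\gamma$ lies in $W$ up to length $\sigma$. By Lemmas \ref{lem:step} and \ref{lem:var}, $|\nabla F|\le Ch_1$ up to length $\sigma+\frac12$. So $F\ge-\ell-C_\kappa\delta\ge-\frac12\log\Lambda$ there, and these points lie in $W$. By induction we reach $z$.
\end{proof}

\subsection{Limit spaces}

\begin{prop}\label{prop:limit}
Let $\Lambda_i\to\infty$ and $\rho_i\ge\Lambda_i^{a+2}$. Suppose $(X_i,\rho_i^{-1}d,\rho_i^{-n}\vol,x_i)$ converges to a space $(Z,d,\mathfrak m,z)$ of essential dimension at least $n$, and $W(\ell_0)$ fills a fixed positive fraction of $B(x_i,\rho_i)$. Then:
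\begin{enumerate}
\item for each fixed $R$, the set $W(2\ell_0)$ fills $1-o(1)$ of $B(x_i,R\rho_i)$;
\item $Z$ is $\RCD(0,n)$, of essential dimension $n$;
\item $\mathfrak m(B(y,s))\le C_1s^n$ for all $y,s$, where $C_1=C_1(n)$.
\end{enumerate}
\end{prop}

\begin{proof}
Along a subsequence, the rescaled measures restricted to $W(\ell_0+j)$ converge to $f_j\mathfrak m$, for $j=0,1,\dots$. Put $f=\sup f_j\le1$. By assumption $f_0\not\equiv0$.

Let $k$ be the essential dimension. Choose a regular Lebesgue point of $f_0$ with $f_0>0$, and splitting maps to $\R^k$ on balls converging to a small ball around it. By (\ref{eq:minimal}) and $\Lambda_i/\rho_i\to0$, at some point of $W$ their $k$ gradients are almost orthonormal and almost in the image of $P$. Hence $k=n$.

\begin{enumerate}
\item By Lemma \ref{lem:spread} and (R4), if $(Z,d/s,y)$ is close enough to $\R^n$, depending on $\kappa$, then
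\[
\fint_{B(y,s)}f\notin(\kappa,1-\kappa).
\]
In particular $f\in\{0,1\}$ almost everywhere. If both values occurred on sets of positive measure, (R3) would join Lebesgue points of the two kinds by a uniformly regular geodesic. For small $s$, the average over $B(y,s)$ would take the value $\frac12$ somewhere along it, which is impossible. So $f=1$, and item 1 follows.

\item We work in the rescaled metrics. Suppose functions $h_i$ have Hessians bounded in $L^2$. The fibres shrink to points, and the measure of the complement of $U$ tends to zero on bounded sets. So (\ref{eq:minimal}) and Lemma \ref{lem:fibration} show that $\Delta h_i-\langle P,\Hess h_i\rangle\to0$ weakly in $L^2$.

Take $h_i\to h$ and $0\le\phi_i\to\phi$ to be heat flows of compactly supported Lipschitz data. Since $|P|^2\le n$, lower semicontinuity gives
\[
\liminf\int\phi_i|\Hess h_i|^2\ge\frac1n\liminf\int\phi_i\langle P,\Hess h_i\rangle^2\ge\frac1n\int\phi(\Delta h)^2 .
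\]
The left side of the inequality in (R2) passes to the limit. Such $h,\phi$ suffice by density, so $Z$ is $\RCD(0,n)$.

\item By the $n$-dimensional Bishop-Gromov inequality, it suffices to treat regular $y$ and small $s$. Put $R=s\rho_i$, and let $u$ be a $\delta$-splitting map for $B(y_i,R)$, where $y_i\to y$ and $\delta=\delta(n)$ is small. Let $A$ be the set of points of $W$ where $|G-I|$ and $|(1-P)\nabla u|$ are at most $\frac1{100}$. Let $A'\subset A\cap B(y_i,R)$ consist of the points where the maximal function of $1_{A^c}+R|\Hess u|$, over radii up to $10R$, is at most $\sqrt\delta$. By item 1 and (\ref{eq:minimal}), $A'$ fills half of $B(y_i,R)$ for large $i$.

Take $z,z'\in A'$ at distance $d\ge r$, and a small $c=c(n)$. The segment inequality provides $p\in A\cap B(z,cd)$ and $q\in B(z',cd)$ with $\int_{\gamma_{pq}}|\Hess u|\le C\sqrt\delta$. This geodesic minimises for length $r/2$ in a chart whose tori have diameter at most $\Lambda\ll r$. Its initial direction is therefore almost normal to the fibre. Hence $|u(p)-u(q)|\ge\frac45d(p,q)$, and $|u(z)-u(z')|\ge d/2$.

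So an $r$-separated subset of $A'$ has at most $C(R/r)^n$ points. A ball of radius $r$ centred in $W$ has volume at most $Cr^n$. Thus $\vol B(y_i,R)\le CR^n$.\qedhere
\end{enumerate}
\end{proof}

\subsection{A covering argument}

For a ball of radius $\rho$, put $w_\sigma(B(x,\rho))=\rho^{-\sigma}\vol B(x,\rho)$. Fix $0<\eta<\frac13$.

\begin{prop}\label{prop:cover}
In the situation of Proposition \ref{prop:limit}, for large $i$ the set $B(x_i,\rho_i)\setminus W$ is covered by balls $B_j$ of radii at most $\rho_i/2$, with
\[
\sum w_{1-\eta}(B_j)\le w_{1-\eta}(B(x_i,\rho_i)).
\]
\end{prop}

\begin{proof}
\begin{enumerate}
\item Choose $\delta\ll\delta_1\ll1$ depending on $n$. Suppose that $\rho\ge\Lambda^{a+1}$, that $B(x,\rho)$ has a $\delta$-splitting map $u$ to $\R^n$, and that $W(2\ell_0)$ fills $1-\delta$ of $B(x,2\rho)$. We claim that $y\in B(x,\rho)$ lies in $W$ whenever
\begin{equation}\label{eq:stop}
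s\fint_{B(y,s)}|\Hess u|^2\le\delta_1^2/\rho\qquad\text{for all }s\le\rho .
\end{equation}

The Poincar\'e inequality, summed over dyadic scales, gives $\fint_{B(y,s)}|G-I|\le C\delta_1$ for all $s\le\rho$. Apply Lemma \ref{lem:spread} with $\kappa=2^{-2n-1}$ to the balls $B(y,2^{-j}\rho/20)$ in turn, until the radius is below $1$. A set filling $1-\kappa$ of one ball fills $\kappa$ of the next, and the losses in $\ell$ sum to at most $C\delta_1$. We end with a point $p\in W(2\ell_0+1)\cap B(y,1)$ satisfying the hypotheses of Lemma \ref{lem:step}. As $F$ is Lipschitz, $y\in W$.

Since $\delta\ll\delta_1$, (\ref{eq:stop}) can only fail for $s\le\rho/10$. By Vitali's lemma, $B(x,\rho)\setminus W$ is covered by balls centred in $B(x,\rho)$, of radii at most $\rho/2$, with
\begin{equation}\label{eq:vitali}
\sum w_1(B_j)\le C\delta_1^{-2}\rho\int_{B(x,2\rho)}|\Hess u|^2\le w_1(B(x,\rho)).
\end{equation}

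\item Let $y\in Z$ be regular, let $y_i\to y$, and let $s_y$ be small. Fix any $\gamma>0$. By (R5) and Proposition \ref{prop:limit}, for large $i$, Step 1 applies to all balls centred in $B(y_i,2s_y\rho_i)$ with radii between $\gamma\rho_i$ and $s_y\rho_i$. Iterating (\ref{eq:vitali}), we cover $B(y_i,s_y\rho_i)\setminus W$ by balls of radii below $\gamma\rho_i$, without increasing the total of $w_1$. The total of $w_{1-\eta}$ is then at most $C\gamma^\eta\rho_i^{n-1+\eta}$.

\item By (R5) and Proposition \ref{prop:limit}(3), the non-regular points of $\overline B(z,1)$ are covered by open balls with arbitrarily small radii and total $w_{1-\eta}$. Add the balls $B(y,s_y)$, extract a finite subcover, and transfer it to $X_i$. Applying Step 2 to the finitely many regular balls, with $\gamma$ small, finishes the proof.\qedhere
\end{enumerate}
\end{proof}

\subsection{Entropy and the shape of the fibres}\label{sec:entropy}

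As the scale decreases, we must prevent the base from collapsing and the lattices from degenerating. Both are controlled by one monotone quantity. Put $D=\operatorname{diam}X$.

\begin{prop}\label{prop:entropy}
Suppose $\vol X\ge D^n/A$ and $\fint_XF\ge-A$. Let $\rho_0\ge\Lambda^4$, and suppose that for all $x$ and $\rho_0\le\rho\le D$,
\[
\vol B(x,\rho)\le2C_1\rho^n,\qquad W\text{ fills }1-\beta(\rho)\text{ of }B(x,\rho).
\]
Assume that $\beta$ is nonincreasing, and that $e(\rho)=\beta(\rho)^{1/2}+\Lambda^{-1}$ has sum at most $1$ over the radii $2^j\rho_0\le D$, $j\ge0$. Then for the same $x,\rho$,
\[
\vol B(x,\rho)\ge c_1\rho^n/A,\qquad\fint_{B(x,\rho)}F\ge-C(n,A)\sqrt{\log D},
\]
where $0<c_1=c_1(n)\le1$.
\end{prop}

\begin{proof}
Let $H=H(x,\cdot,\tau)=e^{-f}$, with $\rho_0^2\le\tau\le D^2$, and abbreviate $e(\sqrt\tau)$ to $e_\tau$. Put
\begin{align*}
S&=\int fH,& \mathcal I&=\int|\nabla f|^2H=\int(\Delta f)H,\\
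Q&=\int|\Hess f|^2H,& E&=\int\Big|\Hess f-\frac P{2\tau}\Big|^2H .
\end{align*}
By (R2) and (R6),
\[
S'=\mathcal I,\qquad\mathcal I'\le-2Q,\qquad\tau\mathcal I\le C,\qquad S=\log\vol B(x,\sqrt\tau)+O(1).
\]
In particular $\int_\tau^{4\tau}Q^{1/2}\le C$.

\begin{enumerate}
\item The $H$-mass of $X\setminus W$ is at most $C\beta(\sqrt\tau)$. The $H$-mass outside $B'=B(x,\tau^{3/4})$ is at most $Ce^{-c\sqrt\tau}$. On the double of $B'$ we have $|\nabla f|\le C\Lambda^{-2}$, so $H$ varies by a factor $1+O(\Lambda^{-1})$ on each fibre meeting $B'$. Using (\ref{eq:minimal}) on these fibres, and Cauchy-Schwarz elsewhere,
\[
\int\langle P,\Hess f\rangle H=\mathcal I+O(e_\tau Q^{1/2}).
\]
Since $|P|^2\le n$, the entropy $\mathcal W=S+\tau\mathcal I-\frac n2\log\tau$ satisfies
\[
\mathcal W'\le-2\tau\Big(Q-\frac{\mathcal I}\tau+\frac n{4\tau^2}\Big)\le-2\tau E+Ce_\tau Q^{1/2}.
\]
The last term has bounded integral. Integrating from $\rho^2$ to $D^2$,
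\[
\log\frac{\vol B(x,\rho)}{\rho^n}\ge-\log A-C+2\int_{\rho^2}^{D^2}\tau E\,d\tau .
\]
This proves the lower volume bound. With the upper volume bound, it also gives $\int\tau E\,d\tau\le C(n,A)$.

\item By Lemma \ref{lem:var},
\[
\frac d{d\tau}\int FH=\int\langle\nabla f,\nabla F\rangle H=\int(\mathcal L_1\Hess f)H .
\]
As $F$ is Lipschitz, the complement of $B'$ contributes $O(1/\tau\Lambda)$. On $B'$ we split $\Hess f$ into $\Hess f-P/2\tau$ and $P/2\tau$. The first part contributes $O(E^{1/2})$, because $H$ is comparable at points a bounded distance apart.

For the second, $|\mathcal L_1P|\le C$ everywhere. In a chart centred at $p\in W$, the vector field $V=\sum x_j\partial_{x_j}$ vanishes at $p$, so $\mathcal L_1\nabla V(p)=0$. Also $\nabla V=P+O(\Lambda^{-1})$ on $B(p,1)$. Hence $|\mathcal L_1P|\le C\Lambda^{-1}$ on $W$, and altogether
\[
\Big|\frac d{d\tau}\int FH\Big|\le CE^{1/2}+Ce_\tau/\tau .
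\]
By Step 1 and Cauchy-Schwarz, the right side has integral at most $C(n,A)\sqrt{\log D}$. At $\tau=D^2$ we have $\int FH\ge-CA$. Since $F\le0$, the lower bound in (R6) finishes the proof.\qedhere
\end{enumerate}
\end{proof}

\subsection{Induction on scales}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Take any sequence $t_i\to0$, and pass to a subsequence as in Proposition \ref{prop:smooth} at one deep point. Put $\Lambda=D^{\eta/(a+2)}$. All statements below are for large $i$.

\begin{enumerate}
\item We have $\vol X\asymp\ep^{-n}$. For a ball $E\Subset O$, the set $Y_t(E)$ has diameter comparable to $\ep^{-1}$ and holds a fixed fraction of the volume. Volume grows at least linearly under nonnegative Ricci curvature, so $D\asymp\ep^{-1}$. By Lemma \ref{lem:seed}, $Y_t(E)\subset W$, and $F$ is bounded there.

Let $\bar F$ be the mean of $F$, and solve $\Delta h=\operatorname{sign}(F-\bar F)-\text{const}$. Then $h$ is Lipschitz, and Lemma \ref{lem:var} and (R2) give
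\[
\fint|F-\bar F|=-\fint\mathcal L_1\Hess h\le C\Big(\fint(\Delta h)^2\Big)^{1/2}\le C .
\]
So $\vol X\ge D^n/A$ and $\bar F\ge-A$, with $A$ independent of $i$.

\item Let $\mathcal C$ be the class of pointed $\RCD(0,n)$ spaces with $\mathfrak m(B(z,1))\ge c_1/A$ and $\mathfrak m(B(y,s))\le C_1s^n$ for all $y,s$. It is compact, and its members have essential dimension $n$. By (R3) it has a compact neighbourhood $\mathcal N$ among pointed $\RCD(0,2n)$ spaces, in which the essential dimension is at least $n$.

Call $(x,\rho)$ \emph{controlled} if $(X,\rho^{-1}d,\rho^{-n}\vol,x)\in\mathcal N$ and $W(\ell_0)$ fills half of $B(x,\rho)$. Limits at scale $D$ contain an open piece of a Riemannian $n$-manifold, coming from $Y_t(E)$. By Step 1 and Proposition \ref{prop:limit}, every pair $(x,D)$ is therefore controlled. Let $\rho_0$ be the smallest number of the form $2^{-j}D\ge D^\eta$ such that all pairs with $\rho_0\le\rho\le D$ are controlled.

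\item Propositions \ref{prop:limit} and \ref{prop:cover} apply to a subsequence of any sequence of such pairs. Hence, uniformly in $x$ and $\rho\in[\rho_0,D]$, we have $\vol B(x,\rho)\le2C_1\rho^n$, the set $W$ fills $1-o(1)$ of $B(x,\rho)$, and the covering of Proposition \ref{prop:cover} exists. Iterate this covering until all radii are below $\rho_0$. The total of $w_{1-\eta}$ does not increase, so
\begin{equation}\label{eq:beta}
\frac{\vol(B(x,\rho)\setminus W)}{\vol B(x,\rho)}\le\beta(\rho):=\min\big(o(1),(\rho_0/\rho)^{1-\eta}\big).
\end{equation}

\item The dyadic sum of $\beta^{1/2}$ tends to zero, and so does $\Lambda^{-1}\log D$. Thus Proposition \ref{prop:entropy} applies. Its volume bound shows that every limit at scale $\rho_0$ lies in $\mathcal C$. By the $n$-dimensional Bishop-Gromov inequality, so does every limit at a scale $\rho\in[\rho_0/2,\rho_0]$.

Since $\sqrt{\log D}=o(\ell_0)$, the bound on $F$ and (\ref{eq:beta}) show that $W(\ell_0)$ fills $1-o(1)$ of every ball of radius $\rho_0$. By doubling, the same holds for radius $\rho$. So all pairs with $\rho\ge\rho_0/2$ are controlled. By the choice of $\rho_0$, this forces $\rho_0<2D^\eta$.
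\end{enumerate}

Now (\ref{eq:beta}) with $\rho=D$ gives $\mu_t(X\setminus W)\le2D^{-(1-\eta)^2}\le\ep^{1-3\eta}$. Lemma \ref{lem:fibration} provides the fibration on $U\supset W$. As $\eta$ and the sequence $t_i$ were arbitrary, the theorem follows.
\end{proof}

\subsection{Optimality of the exponent}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $E_t=\C^*/t^{\Z}$ be the Tate curve, and take $X_t=\mathbb P^1\times E_t^{n-1}$ with a product polarisation. Let $B_t$ be the pullback of
\[
\tfrac23[0]+\tfrac13[t]+\tfrac13[1]+\tfrac23[\infty].
\]
Then $\Omega_t$ is the product of the invariant form on $E_t^{n-1}$ with
\[
\alpha_t=z^{-2/3}(z-t)^{-1/3}(z-1)^{-1/3}dz .
\]
For $|t|\ll|z|\ll1$ we have $|\alpha_t|\sim|dz/z|$. So the degeneration is maximal, and $|\alpha_t|^2$ has area $O(\ep^{-1})$. The CY metric is the product of a multiple of $|\alpha_t|^2$ with a flat metric.

Let $T\subset X_t^\circ$ be an embedded special Lagrangian torus homotopic to a vanishing torus. The parallel $1$-forms $d\log|z_j|$ from the elliptic factors are exact on $T$. Their primitives are harmonic because $T$ is minimal, so these forms vanish on $T$. Being Lagrangian, $T$ is then invariant under the rotations of the $z_j$. Hence $T=\gamma\times(S^1)^{n-1}$, where $\gamma$ is a simple closed geodesic of $|\alpha_t|^2$ avoiding the cone points.

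For some $s>0$ independent of $t$, the ball of radius $3s$ about $z=\infty$ is a flat cone of angle $2\pi/3$. A geodesic whose closest approach to the apex is $d<s$ crosses itself at distance $d/\cos(\pi/3)=2d$. So $\gamma$ avoids the ball of radius $s$. The product of this ball with $E_t^{n-1}$ is disjoint from $U_t$, and has $\mu_t$-measure at least $c\ep$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} Ambrosio, L.; Honda, S. New stability results for sequences of metric measure spaces with uniform Ricci bounds from below. Measure theory in non-smooth spaces, De Gruyter, 2017.

\bibitem{And} Anderson, M. Convergence and rigidity of manifolds under Ricci curvature bounds. Invent. Math. 102 (1990).

\bibitem{BL} Blum, H.; Liu, Y. Valuative independence for Calabi--Yau varieties. arXiv:2604.27890.

\bibitem{BEGZ} Boucksom, S.; Eyssidieux, P.; Guedj, V.; Zeriahi, A. Monge-Amp\`ere equations in big cohomology classes. Acta Math. 205 (2010).

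\bibitem{BJ} Boucksom, S.; Jonsson, M. Tropical and non-Archimedean limits of degenerating families of volume forms. J. \'Ec. polytech. Math. 4 (2017).

\bibitem{BGHZ} Brena, C.; Gigli, N.; Honda, S.; Zhu, X. Weakly non-collapsed RCD spaces are strongly non-collapsed. arXiv:2110.02420.

\bibitem{BPS} Bru\`e, E.; Pasqualetto, E.; Semola, D. Rectifiability of RCD$(K,N)$ spaces via $\delta$-splitting maps. arXiv:2001.07911.

\bibitem{BS} Bru\`e, E.; Semola, D. Constancy of the dimension for RCD$(K,N)$ spaces via regularity of Lagrangian flows. Comm. Pure Appl. Math. 73 (2020).

\bibitem{CC} Cheeger, J.; Colding, T. Lower bounds on Ricci curvature and the almost rigidity of warped products. Ann. of Math. 144 (1996).

\bibitem{ChN} Cheeger, J.; Naber, A. Lower bounds on Ricci curvature and quantitative behavior of singular sets. Invent. Math. 191 (2013).

\bibitem{CN} Colding, T.; Naber, A. Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications. Ann. of Math. 176 (2012).

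\bibitem{Dem} Demailly, J.-P. Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete. Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).

\bibitem{Deng} Deng, Q. H\"older continuity of tangent cones in RCD$(K,N)$ spaces and applications to non-branching. arXiv:2009.07956.

\bibitem{DPG} De Philippis, G.; Gigli, N. Non-collapsed spaces with Ricci curvature bounded from below. J. \'Ec. polytech. Math. 5 (2018).

\bibitem{DS} Donaldson, S.; Sun, S. Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry. Acta Math. 213 (2014).

\bibitem{EKS} Erbar, M.; Kuwada, K.; Sturm, K.-T. On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces. Invent. Math. 201 (2015).

\bibitem{EGZ} Eyssidieux, P.; Guedj, V.; Zeriahi, A. Singular K\"ahler-Einstein metrics. J. Amer. Math. Soc. 22 (2009).

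\bibitem{Gigli} Gigli, N. Nonsmooth differential geometry. Mem. Amer. Math. Soc. 251 (2018).

\bibitem{GW} Gross, M.; Wilson, P. M. H. Large complex structure limits of K3 surfaces. J. Differential Geom. 55 (2000).

\bibitem{GP} Guenancia, H.; P\u aun, M. Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors. J. Differential Geom. 103 (2016).

\bibitem{Honda} Honda, S. Bakry-\'Emery conditions on almost smooth metric measure spaces. Anal. Geom. Metr. Spaces 6 (2018).

\bibitem{Hor} H\"ormander, L. An introduction to complex analysis in several variables. Third edition, North-Holland, 1990.

\bibitem{HJMM} Hultgren, J.; Jonsson, M.; Mazzon, E.; McCleerey, N. Tropical and non-Archimedean Monge-Amp\`ere equations for a class of Calabi-Yau hypersurfaces. Adv. Math. 439 (2024).

\bibitem{JLZ} Jiang, R.; Li, H.; Zhang, H. Heat kernel bounds on metric measure spaces and some applications. Potential Anal. 44 (2016).

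\bibitem{JZ} Jiang, R.; Zhang, H. Hamilton's gradient estimates and a monotonicity formula for heat flows on metric measure spaces. Nonlinear Anal. 131 (2016).

\bibitem{KW} Kapovitch, V.; Wilking, B. Structure of fundamental groups of manifolds with Ricci curvature bounded below. arXiv:1105.5955.

\bibitem{Kit} Kitabeppu, Y. A sufficient condition to a regular set of positive measure on RCD spaces. arXiv:1708.04309.

\bibitem{Kol} Ko\l odziej, S. The complex Monge-Amp\`ere equation. Acta Math. 180 (1998).

\bibitem{LiFermat} Li, Y. Strominger-Yau-Zaslow conjecture for Calabi-Yau hypersurfaces in the Fermat family. Acta Math. 229 (2022).

\bibitem{LiNA} Li, Y. Metric SYZ conjecture and non-Archimedean geometry. Duke Math. J. 172 (2023).

\bibitem{LiSkoda} Li, Y. Uniform Skoda integrability and Calabi-Yau degeneration. Anal. PDE 17 (2024).

\bibitem{Li26} Li, Y. Valuative independence and metric SYZ conjecture. arXiv:2605.00516.

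\bibitem{LT} Li, Y.; Tosatti, V. Diameter bounds for degenerating Calabi-Yau metrics. arXiv:2006.13068.

\bibitem{Ni} Ni, L. The entropy formula for linear heat equation. J. Geom. Anal. 14 (2004).

\bibitem{Savin} Savin, O. Small perturbation solutions for elliptic equations. Comm. Partial Differential Equations 32 (2007).

\bibitem{Zhang} Zhang, Y. Collapsing of Calabi-Yau manifolds and special Lagrangian submanifolds. arXiv:0911.1028.

\end{thebibliography}
\end{document}
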